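\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\title{Property (T) and Dirac Operators for Quantum Loop Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\az}{\triangleright}
\newcommand{\za}{\triangleleft}
\newcommand{\deb}{\bar{\partial}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\inner}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
For $0<q<1$, the compact form of a quantum affine algebra $U_q(\g)$ has Kazhdan's property (T) if and only if $\g\neq\widehat{\mathfrak{sl}}_2$. The spectral gap is at least $q+q^{-1}-2$, and this bound is optimal. Cohomology with unitary coefficients on the associated building vanishes in positive degrees below the rank. In rank at least two, we deduce that every integrable highest weight module is isolated among unitary modules, and that the Dolbeault operator of every line bundle on the quantum affine flag manifold has a spectral gap. Property (T) and the gap both fail for classical loop groups.
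\end{abstract}

\maketitle

\section{Introduction}
Dirac operators on $q$-deformed flag manifolds go back to \cite{DS03,Kra04}, and the main difficulty has always been to bound their spectrum from below. For quantum projective spaces, D'Andrea and D\k{a}browski did this by comparing the square of the operator with a Casimir element \cite{DD10}. Later estimates use Parthasarathy formul{\ae} \cite{Mat18} or curvature identities \cite{DOS22}. Much less is available for the flag manifolds of loop groups \cite{PS86}. There the space of square integrable sections is usually replaced by a sum of positive energy representations, and on general unitary modules the Casimir element is not defined.

We show here that $q$-deformation makes loop groups rigid. Let $U_q(\g)$ be a quantized Kac--Moody algebra with the compact involution $E_i^*=F_i$. We say that it has \emph{property} (T) if there is $\varepsilon>0$ such that, whenever a unitary integrable module contains a unit vector $v$ with
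$$
\sum\nolimits_i\big(\|E_iv\|^2+\|F_iv\|^2\big)<\varepsilon\;,
$$
its completion contains a non-zero \emph{invariant} vector, i.e.~one annihilated by all $E_i$ and $F_i$. For $\g$ of any finite or affine type except $A_1^{(1)}$, and for $v$ of weight zero, we prove that
\begin{equation}\label{eq:main}
\sum\nolimits_i\|E_iv\|^2\geq(q+q^{-1}-2)\;\mathrm{dist}(v,\text{invariant vectors})^2\;.
\end{equation}
This gives property (T), which is false in type $A_1^{(1)}$ (Theorem \ref{thm:T}). The same theorem covers many indefinite types, and determines the first eigenvalue of $\sum_iF_iE_i$ on every finite-dimensional full quantum flag manifold. An analogue of Garland's vanishing theorem \cite{Gar73} follows (Theorem \ref{thm:Garland}).

We then turn to quantum affine flag manifolds. Their function algebras act by bounded operators on the Peter--Weyl sum of positive energy modules. Each line bundle carries an equivariant self-adjoint operator $D_\lambda=\deb+\deb^\dag$ having bounded commutators with functions. If the Dynkin diagram has at least three nodes, the non-zero spectrum of $D_\lambda$ stays away from the origin (Theorem \ref{thm:gap}). We stress that $D_\lambda$ involves only forms of degree $0$ and $1$, and that we do not obtain a spectral triple: at positive level the eigenspaces are infinite-dimensional modules, so the resolvent is not compact.

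Deriving property (T) from angles between fixed subspaces is a method of Dymara and Januszkiewicz \cite{DJ02}, sharpened in \cite{EJ10,Kas11}, and in \cite{GO19} for higher cohomology. For groups acting on buildings it can give exact gaps \cite{CLT26}. The new ingredient is an identity, forced by the quadratic Serre relation, which bounds the angle between two simple root subgroups sharply and in all unitary modules at once (Proposition \ref{prop:angle}). The passage to highest weight modules adapts the tensor product argument of Wang \cite{Wan75}, with finite quantum dimension in place of finite dimension. The closest rigidity result for $q$-deformations known to us is Arano's property (T) for Drinfeld doubles \cite{Ara18}, which deform groups that already have the property.

For $q=1$ the constant in \eqref{eq:main} vanishes, and both property (T) and the gap of $D_\lambda$ are lost. Dirac operators for classical loop groups are studied in \cite{Lan01,FHT11,CH15,Tak17}, and invariant measures in \cite{Pic95}. A family of Dirac operators for quantum affine algebras, of a different kind from ours, appears in \cite{Mic10}.

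The sections are arranged as follows. Sec.~\ref{sec:sl2} treats the exceptional algebra. Sec.~\ref{sec:pre} sets up unitary modules, and Sec.~\ref{sec:angles} contains the estimates in rank two. The flag manifold and its line bundles are introduced in Sec.~\ref{sec:flag}, and the three theorems are proved in Sec.~\ref{sec:main}. Appendix \ref{app:A} collects facts about projections, and Appendix \ref{app:B} gives the counterexamples at $q=1$.

\section{The exceptional case of $\widehat{\mathfrak{sl}}_2$}\label{sec:sl2}
The one affine algebra without a gap shows what has to be estimated. Write $[x]=(q^x-q^{-x})/(q-q^{-1})$. The algebra $U_q(\widehat{\mathfrak{sl}}_2)$ contains two copies of $U_q(\mathfrak{su}(2))$, labelled by $i=0,1$; full conventions are in Sec.~\ref{sec:pre}.

Fix $0\leq s<[2]$. Take a plane with basis $h_0,h_1$, where $\|h_i\|^2=[2]$ and $\inner{h_0,h_1}=s$, and add two orthonormal vectors $x_\pm$ orthogonal to it. Let $M_s$ be the tensor product of this space with $\C[z,z^{-1}]$, the powers of $z$ being orthonormal. For $h$ in the plane, give $hz^n$ the weight $n(\alpha_0+\alpha_1)$ and $x_\pm z^n$ the weight $n(\alpha_0+\alpha_1)\pm\alpha_1$. Define operators commuting with $z$ by
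\begin{align*}
E_1x_-&=h_1\;, & E_1h&=\inner{h_1,h}\,x_+\;, & E_1x_+&=0\;,\\
E_0x_+&=zh_0\;, & E_0h&=\inner{h_0,h}\,zx_-\;, & E_0x_-&=0\;,
\end{align*}
and $F_i=E_i^*$. Each copy of $U_q(\mathfrak{su}(2))$ acts with spins $0$ and $1$. For reasons of weight, $[E_1,F_0]$ and the Serre element
$$
E_1^3E_0-[3]E_1^2E_0E_1+[3]E_1E_0E_1^2-E_0E_1^3
$$
need only be tested on $x_-$. They vanish there, since $E_1^3=0$ and
$$
E_1F_0x_-=F_0E_1x_-=sz^{-1}x_+\;,\qquad E_1^2E_0E_1x_-=E_1E_0E_1^2x_-=s[2]zx_+\;.
$$
The other relations follow by symmetry and adjunction.

The completion of $M_s$ has no non-zero invariant vector. Yet $v=h_0-h_1$ satisfies
$$
\sum\nolimits_i\big(\|E_iv\|^2+\|F_iv\|^2\big)=2([2]-s)\|v\|^2\;.
$$
Letting $s\to[2]$, we see that $U_q(\widehat{\mathfrak{sl}}_2)$ does not have property (T). The lines $h_0^\perp$ and $h_1^\perp$ fixed by the two copies meet at an angle with cosine $s/[2]$, and nothing prevents this angle from closing.

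\section{Preliminaries about $U_q(\g)$}\label{sec:pre}
Let $(a_{ij})_{i,j\in I}$ be an indecomposable generalized Cartan matrix, and $d_i$ coprime positive integers with $d_ia_{ij}=d_ja_{ji}$. Fix a lattice $\Lambda$ of integral weights containing fundamental weights and the linearly independent simple roots $\alpha_i$. Write $\mu_i$ for the value of $\mu\in\Lambda$ on the $i$-th coroot, so that $(\alpha_j)_i=a_{ij}$. Fix a non-degenerate symmetric real form with $(\alpha_i,\mu)=d_i\mu_i$, and $\rho\in\Lambda$ with all $\rho_i=1$. For $0<q<1$ let $q_i=q^{d_i}$, and let $[x]_i$ be the number $[x]$ with $q_i$ in place of $q$.

The Hopf $*$-algebra $U=U_q(\g)$ is generated by $E_i$, $F_i=E_i^*$ and self-adjoint group-like elements $K_\gamma$, depending multiplicatively on $\gamma\in\Lambda$. With $K_i=K_{\alpha_i}$, the relations are the quantum Serre relations and
$$
K_\gamma E_iK_\gamma^{-1}=q^{(\gamma,\alpha_i)/2}E_i\;,\qquad [E_i,F_j]=\delta_{ij}\frac{K_i^2-K_i^{-2}}{q_i-q_i^{-1}}\;.
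$$
If $a_{ji}=-1$, the Serre relation reads
\begin{equation}\label{eq:Serre}
E_iE_j^2-[2]_jE_jE_iE_j+E_j^2E_i=0\;.
\end{equation}
As in \cite{DD10} we use $\Delta(E_i)=E_i\otimes K_i+K_i^{-1}\otimes E_i$, so that $S(E_i)=-q_iE_i$.

\subsection{Unitary modules}
A \emph{unitary module} is a $*$-representation of $U$ on a pre-Hilbert space $M=\bigoplus_{\mu\in\Lambda}M_\mu$, where $K_\gamma$ acts on $M_\mu$ by $q^{(\gamma,\mu)/2}$ and all $E_i,F_i$ are locally nilpotent. The weight spaces may be infinite-dimensional. Inner products are linear in the second variable, and $\hM$ denotes the completion.

For $J\subset I$, let $U_J$ be generated by all $K_\gamma$ and by $E_j,F_j$ with $j\in J$. Let $\hM^J\subset\hM$ be the orthogonal complement of $\sum_{j\in J}F_jM$, let $P_J$ be the projection onto it, and put $Q_J=1-P_J$. For singletons we write $U_i,P_i,Q_i$. Thus $\hM^I$ is the space of highest weight vectors in $\hM$, and the invariant vectors are spanned by those $\hM^I_\mu$ for which all $\mu_i=0$.

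Suppose $J$ has finite type, and let $U_J^+$ be generated by the $E_j$, $j\in J$. Then
\begin{equation}\label{eq:fin}
\dim\Big(U_J^+\big/\sum\nolimits_{j\in J}U_J^+E_j^n\Big)<\infty\qquad\text{for all }n\;,
\end{equation}
and likewise for the $F_j$, see \cite[Ch.~5]{Jan96}. Hence $M$ is a sum of finite-dimensional irreducible $U_J$-modules, $P_J$ preserves $M$, and $P_JM$ is the joint kernel of the $E_j$, $j\in J$.

For $v\in M_\mu$ and $m=\mu_i\geq0$, the representation theory of $U_i$ gives
\begin{gather}
\|E_iv\|^2\geq[m+2]_i\,\|Q_iv\|^2\;,\label{eq:rankone}\\
P_iv=\sum_{k\geq0}\frac{(-1)^k[m+1]_i!}{[k]_i!\,[m+k+1]_i!}\,F_i^kE_i^kv\;.\label{eq:proj}
\end{gather}
Indeed, the right hand side of \eqref{eq:proj} is killed by $E_i$ and equals $v$ modulo $F_iM$. If $m<0$ then $\|E_iv\|\geq\|v\|$, and if $m>0$ then $\|F_iv\|\geq\|v\|$.

The conjugate space $\overline{M}$ is a unitary module, with opposite weights and with $E_i\bar v=-\overline{F_iv}$. We identify $\bar v\otimes w\in\overline{M}\otimes N$ with the operator $w\inner{v,\cdot\,}$, so the completion of $\overline{M}\otimes N$ consists of Hilbert--Schmidt operators. Let $R$ act on vectors of weight $\mu$ by $q^{-(\rho,\mu)}$. A tensor of weight zero can be written $\varphi=\psi R$ with $\psi$ preserving weights, and then
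\begin{equation}\label{eq:int}
E_i\cdot\varphi=E_i\varphi K_i-K_i\varphi E_i=(E_i\psi-\psi E_i)K_iR\;,
\end{equation}
with the same formula for $F_i$. So $P_i\varphi=\varphi$ if and only if $\psi$ is $U_i$-linear. This remains true in the completion, where $U_i$-linearity is understood on each completed isotypic component.

\subsection{Highest weight modules}
In this subsection $\g$ is affine. For $\lambda$ dominant, let $V(\lambda)$ be the irreducible module with highest weight vector $v_\lambda$. Its character is given by the Weyl--Kac formula for every $0<q<1$ \cite{Tan15}. So the Gram matrix of the monomials $F_{i_1}\cdots F_{i_n}v_\lambda$ of a given weight, for the contravariant form, has constant rank for $0<q\leq1$. It is continuous in $q$ and positive semidefinite at $q=1$ \cite[Theorem 11.7]{Kac90}. Hence $V(\lambda)$ is unitary, and we take $\|v_\lambda\|=1$.

The number of positive roots of height at most $n$, counted with multiplicity, is $O(n)$. Therefore the quantum dimension is finite:
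\begin{equation}\label{eq:qdim}
d(\lambda):=\mathrm{Tr}_{V(\lambda)}(R^2)\leq q^{-2(\rho,\lambda)}\prod\nolimits_{\alpha>0}\big(1-q^{2(\rho,\alpha)}\big)^{-\mathrm{mult}\,\alpha}<\infty\;.
\end{equation}

\begin{lemma}\label{lemma:Schur}
Let $M$ be a unitary module.
\begin{itemize}
\item[(i)] If $a\in\hM^I_\nu$ is non-zero, then $\nu$ is dominant and there is a unique map $T_a:V(\nu)\to\hM$ which is $U_i$-linear for all $i$ and sends $v_\nu$ to $a$. It satisfies $T_a^*T_b=\inner{a,b}$, and $T_a^*:M\to V(\nu)$ is a module map.
\item[(ii)] The invariant vectors of weight zero in the completion of $\overline{M}\otimes M$ have the orthonormal basis $d(\nu)^{-1/2}\,T_bRT_a^*$, where $\nu$ is dominant and $a,b$ run over an orthonormal basis of $\hM^I_\nu$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Through adjoints, $U$ acts on the antilinear functionals on $M$, and these contain $\hM$. There $Ua$ is a highest weight module, so each $E_i$ is locally nilpotent on it. A weight vector $w\in\hM$ killed by a power of $E_i$ lies in finitely many $U_i$-isotypic components, so $U_iw\subset\hM$. By induction on the length of monomials in the $F_i$, we get $Ua\subset\hM$, and $Ua$ is a unitary module. It is therefore irreducible and isomorphic to $V(\nu)$. The other claims follow.

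(ii) By \eqref{eq:int} and \eqref{eq:qdim} these operators are invariant and orthonormal. Let $\varphi=\psi R$ be invariant and orthogonal to all of them. For $a\in\hM^I_\nu$ we have $\psi a\in\hM^I_\nu$ and $\psi T_a=T_{\psi a}$, so
$$
0=\inner{T_bRT_a^*,\varphi}=d(\nu)\inner{b,\psi a}\;.
$$
Thus $\psi$ vanishes on every $\hM^I_\nu$.

Suppose $\psi\neq0$. The operator $\psi^*\psi$ is compact on each weight space, so it has an eigenvalue $s>0$. An eigenvector of weight $\mu$ for this eigenvalue gives $sq^{-2(\rho,\mu)}\leq\|\varphi\|^2$, which bounds $(\rho,\mu)$ from above. If the eigenvector is not fixed by $P_i$, then applying $E_i$ to a suitable $U_i$-isotypic component of it gives an eigenvector of weight $\mu+\alpha_i$. After finitely many such steps we reach an eigenvector in $\hM^I$, a contradiction.
\end{proof}

\section{Angles between root subgroups}\label{sec:angles}
We write $c(P,P')$ for the cosine of the angle between the ranges of two projections, taken modulo their intersection (Appendix \ref{app:A}).

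\subsection{Weight zero}
For $i\neq j$ put
\begin{equation}\label{eq:cij}
c_{ij}:=\left(\frac{[a_{ij}]_i\,[a_{ji}]_j}{[2]_i\,[2]_j}\right)^{1/2}.
\end{equation}

\begin{prop}\label{prop:angle}
Suppose $a_{ji}\in\{0,-1\}$, and put $a=-a_{ij}$. Let $M$ be a unitary module and $\mu_i=\mu_j=0$. Every $u\in M_\mu$ with $E_iu=0$ satisfies
\begin{equation}\label{eq:key}
\|E_iP_ju\|^2=\frac{[a]_i}{[2]_j}\,\|Q_ju\|^2\;.
\end{equation}
Consequently $c(P_i,P_j)\leq c_{ij}$ on $\hM_\mu$.
\end{prop}

\begin{proof}
If $a=0$, then $E_i$ commutes with $P_j$ and both sides of \eqref{eq:key} vanish. Let $a_{ji}=-1$, so that $q_j=q_i^a$. Put $y=E_iE_ju$. Its weight has $j$-th component $1$. From \eqref{eq:Serre} and $E_iu=0$ we get by induction
\begin{equation}\label{eq:ind}
E_iE_j^nu=[n]_j\,E_j^{n-1}y\;,\qquad n\geq1\;.
\end{equation}
Since $\mu_i=0$, also $F_iu=0$. So $E_j^nu$ is killed by $F_i$, and its weight has $i$-th component $-na$. It follows that
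$$
\|E_iE_j^nu\|^2=[na]_i\|E_j^nu\|^2=[a]_i[n]_j\|E_j^nu\|^2\;.
$$
Comparison with \eqref{eq:ind} gives
\begin{equation}\label{eq:mom}
[a]_i\,\|E_j^nu\|^2=[n]_j\,\|E_j^{n-1}y\|^2\;.
\end{equation}
Put $t_n=(-1)^{n-1}/([n]_j!\,[n+1]_j!)$. Formula \eqref{eq:proj}, for $m=0$ and for $m=1$, says that
$$
Q_ju=\sum_{n\geq1}t_nF_j^nE_j^nu\;,\qquad P_jy=[2]_j\sum_{n\geq1}t_n[n]_j\,F_j^{n-1}E_j^{n-1}y\;.
$$
Apply $E_i$ to the first equation and use \eqref{eq:ind}. Separately, pair the first equation with $u$ and use \eqref{eq:mom}. The results are
$$
E_iQ_ju=\frac{F_jP_jy}{[2]_j}\;,\qquad [a]_i\,\|Q_ju\|^2=\frac{\|P_jy\|^2}{[2]_j}\;.
$$
Now $P_jy$ is a highest weight vector of spin $\frac12$, so $\|F_jP_jy\|=\|P_jy\|$. As $E_iP_ju=-E_iQ_ju$, we obtain \eqref{eq:key}.

Together with \eqref{eq:rankone} this gives $\|Q_iP_ju\|\leq c_{ij}\|Q_ju\|$. Only bounded operators occur here, so the inequality extends to all $u\in P_i\hM_\mu$. For $X=P_iP_jP_i$ on this space it reads $X(1-X)\leq c_{ij}^2(1-X)$. Hence the spectrum of $X$ lies in $[0,c_{ij}^2]\cup\{1\}$.
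\end{proof}

\subsection{Arbitrary weight}
For other weights we need only a qualitative bound. It comes from an asymptotic orthogonality established by Yuncken \cite{Yun13} for compact Lie groups and by Voigt and Yuncken \cite{VY15} for $SU_q(n)$. The proof below applies to all finite types of rank two.

\begin{lemma}\label{lemma:rank2}
Let $J=\{i,j\}$ be of finite type and $\mu\in\Lambda$. There is a constant $C$ such that
$$
\|Q_Jv\|\leq C\big(\|Q_iv\|+\|Q_jv\|\big)
$$
for all unitary modules $M$ and all $v\in M_\mu$.
\end{lemma}

\begin{proof}
By \eqref{eq:two}, we must bound $c(P_i,P_j)$ away from $1$ on $N_\mu$, uniformly in the finite-dimensional irreducible $U_J$-module $N$. This cosine is less than $1$ for each $N$, and depends only on the components $(\nu_i,\nu_j)$ of the highest weight. So it suffices to show that $\|P_iP_j\|\to0$ on $N_\mu$ as $\nu_i+\nu_j\to\infty$. We abbreviate this limit by $N\to\infty$.

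Assume first $\mu_i=\mu_j=0$. For $k\in J$ and $|w|<1$, let $A_k(w)$ act on the part of $N_\mu$ with $U_k$-spin $p$ by the Blaschke product
$$
b_{k,p}(w)=\prod_{n=1}^p\frac{w-q_k^{2n}}{1-q_k^{2n}w}\;.
$$
Let $s_{k_1}\cdots s_{k_m}$ be one of the two reduced words for the longest element of the Weyl group of $J$. Put $n_r=(\rho,s_{k_m}\cdots s_{k_{r+1}}\alpha_{k_r})$. These are positive integers, and $n_1=d_{k_1}$. The operator
$$
B(z)=A_{k_1}(z^{n_1})\cdots A_{k_m}(z^{n_m})
$$
is the same for both words. Indeed, $b_{k,p}(q_k^{2x})=\prod_{n=1}^p[n-x]_k/[n+x]_k$ is the rank one dynamical Weyl group operator on weight zero at the parameter $-x-1$ \cite[Sec.~3]{EV02}. So $B(q^{2x})$ is the operator of the longest element at $-x\rho-\rho$, which does not depend on the word \cite[Sec.~4.1]{EV02}.

At $z=q^{2n}$ the leftmost factor kills all spins $p\geq n$. Using both words, we see that the range of $B(q^{2n})$ is killed by $E_i^n$ and by $E_j^n$. If it contains $v\neq0$, then the highest weight vector of $N$ lies in $U_J^+v$, and \eqref{eq:fin} bounds $\nu_i+\nu_j$. So for each $n$ we have $B(q^{2n})=0$ when $N$ is large. Since $B$ is holomorphic and contractive on the unit disc, the Schwarz lemma gives, for any $n_0$ and large $N$,
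$$
\|B(z)\|\leq\prod_{n=1}^{n_0}\left|\frac{z-q^{2n}}{1-q^{2n}z}\right|.
$$
Hence $\|B(z)\|\to0$ as $N\to\infty$, for each $z\in(0,1)$.

Take any sequence $N\to\infty$, and pass to a Hilbert space ultraproduct of the $N_\mu$. There $B(z)=0$. Let $\Pi_k$ be the sum over $p$ of the ultraproducts of the projections onto $U_k$-spin $p$. Since $b_{k,p}(w)\to0$ as $p\to\infty$, the operator $A_k(w)$ vanishes on the kernel of $\Pi_k$. Since $b_{k,p}(1)=1$, it tends strongly to $\Pi_k$ as $w\uparrow1$. Thus $\Pi_{k_1}\cdots\Pi_{k_m}=0$. The positive operator $\Pi_i\Pi_j\Pi_i$ is then nilpotent, so $\Pi_i\Pi_j=0$. As $P_k\leq\Pi_k$, this proves $\|P_iP_j\|\to0$.

For general $\mu$ we may assume $\mu_i,\mu_j\geq0$, since otherwise $P_iP_j=0$ on $N_\mu$. Let $V$ be the irreducible $U_J$-module with unit highest weight vector $v_\mu$. For $u\in P_kN_\mu$, let $\psi:V\to N$ be the $U_k$-linear map that sends $v_\mu$ to $u$ and vanishes on $(U_kv_\mu)^\perp$. Put $\iota_k(u)=q^{(\rho,\mu)}\psi R$. By \eqref{eq:int} this lies in $P_k(\overline{V}\otimes N)_0$, and $\|\iota_k\|$ does not depend on $N$. The weights of $U_iv_\mu$ and $U_jv_\mu$ have only $\mu$ in common, so
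$$
\inner{\iota_i(u),\iota_j(u')}=\inner{u,u'}\;.
$$
All irreducible constituents of $\overline{V}\otimes N$ tend to infinity with $N$, so the first case applies.
\end{proof}

\section{The quantum affine flag manifold and its line bundles}\label{sec:flag}
In this section $\g$ is affine. Let $\A$ be the space of matrix coefficients $c_{\xi,\eta}(X)=\inner{\xi,X\eta}$, where $X\in U$ and $\xi,\eta$ lie in some unitary module $M$. It is a $*$-algebra for
$$
(ab)(X)=a(X_{(1)})\,b(X_{(2)})\;,\qquad a^*(X)=\overline{a(S(X)^*)}\;.
$$
Products are coefficients of tensor products, and for $\xi\in M_\alpha$, $\eta\in M_\beta$ we have
\begin{equation}\label{eq:star}
c_{\xi,\eta}^*=q^{(\rho,\beta-\alpha)}c_{\bar\xi,\bar\eta}\;.
\end{equation}
We regard $\A$ as the function algebra of the quantum loop group. It carries the commuting actions $X\az c_{\xi,\eta}=c_{\xi,X\eta}$ and $c_{\xi,\eta}\za X=c_{X^*\xi,\eta}$.

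\subsection{The invariant state}
Imitating Godement's mean on coefficients of a group \cite{God48}, we put
$$
h(c_{\xi,\eta})=\inner{\xi,P_I\eta_0}\;,
$$
where $\eta_0$ is the component of $\eta$ of weight zero.

\begin{prop}\label{prop:PW}
The functional $h$ is a well defined state, and $\A$ acts on its GNS space $L^2$ by bounded operators, with $\|c_{\xi,\eta}\|\leq\|\xi\|\|\eta\|$. There is a unitary isomorphism
$$
L^2\simeq\bigoplus\nolimits_{\nu\text{ dominant}}\overline{V(\nu)}\otimes V(\nu)\qquad\text{(completed sum)},
$$
under which $\az$ is the given action on the second factors and $\za$ acts on the first.
\end{prop}

\begin{proof}
Let $\A_i$ be the algebra of coefficients of finite-dimensional $\Lambda$-graded $*$-representations of $U_i$. It is the function algebra of a compact quantum group, with Haar state $c_{\xi,\eta}\mapsto\inner{\xi,P_i\eta_0}$ \cite[Ch.~11]{KS97}. For a word $(i_1,\ldots,i_m)$, the formula
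$$
\pi(a)(X_1\otimes\cdots\otimes X_m)=a(X_1\cdots X_m)
$$
defines a unital $*$-homomorphism $\pi:\A\to\A_{i_1}\otimes\cdots\otimes\A_{i_m}$. Composing it with the product of the Haar states gives the state $h'(c_{\xi,\eta})=\inner{\xi,P_{i_1}\cdots P_{i_m}\eta_0}$.

Let $\|\xi\|=1$, and complete $\xi$ to an orthonormal basis $(\xi_k)$ of the finite-dimensional space $\C\xi+U_{i_1}\cdots U_{i_m}\eta$. The antipode axiom gives $\sum_k\pi(c_{\xi_k,\eta}^*c_{\xi_k,\eta})=\|\eta\|^2$. Hence
$$
0\leq h'(b^*c_{\xi,\eta}^*c_{\xi,\eta}b)\leq\|\eta\|^2h'(b^*b)\;,\qquad b\in\A\;.
$$
Take for the word $n$ repetitions of an enumeration of $I$. By Halperin's theorem \cite{Hal62}, the products of projections converge strongly to $P_I$ as $n\to\infty$. So $h'\to h$ pointwise, which proves the first assertion.

For $\xi,\xi'\in M_\alpha$ and $\eta,\eta'\in M_\beta$, formula \eqref{eq:star} and Lemma \ref{lemma:Schur}(ii) give
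$$
h(c_{\xi,\eta}^*c_{\xi',\eta'})=\sum_\nu\frac{q^{-2(\rho,\alpha)}}{d(\nu)}\sum_{a,b}\inner{T_b^*\xi',T_a^*\xi}\inner{T_a^*\eta,T_b^*\eta'}\;.
$$
Coefficients with different pairs of weights are orthogonal. Therefore
\begin{equation}\label{eq:Fourier}
c_{\xi,\eta}\mapsto\sum\nolimits_{\nu,a}d(\nu)^{-1/2}\;\overline{RT_a^*\xi}\otimes T_a^*\eta
\end{equation}
is an isometry. Its range is dense, as one sees by taking $M=V(\nu)$. The claim about the actions holds because the $T_a^*$ are module maps.
\end{proof}

\subsection{The Dolbeault operator}
Let $\Gamma_\lambda\subset\A$ be the subspace of weight $\lambda$ for $\az$. Then $\Gamma_0$ is the function algebra of the \emph{quantum affine flag manifold}, and the $\Gamma_0$-bimodule $\Gamma_\lambda$ plays the role of the sections of a line bundle. Its closure in $L^2$ is
$$
\HH_\lambda\simeq\bigoplus\nolimits_\nu\overline{V(\nu)}\otimes V(\nu)_\lambda\;.
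$$
The Cauchy--Riemann equations are generated by the simple root directions, so we define
$$
\deb:\Gamma_\lambda\to\bigoplus\nolimits_{i\in I}\Gamma_{\lambda+\alpha_i}\;,\qquad\deb b=(E_i\az b)_{i\in I}\;.
$$
Its formal adjoint is $\deb^\dag(b_i)=\sum_iF_i\az b_i$. Let $D_\lambda=\deb+\deb^\dag$, acting in $\HH_\lambda\oplus\bigoplus_i\HH_{\lambda+\alpha_i}$. For $\g=\mathfrak{sl}_2$ the same formula gives the twisted Dirac operators on the standard Podle\'s sphere.

\begin{lemma}
The operator $D_\lambda$ is essentially self-adjoint, commutes with $\za$, and has bounded commutators with $\Gamma_0$.
\end{lemma}

\begin{proof}
It is symmetric, and on the summand labelled by $\nu$ it is the identity of $\overline{V(\nu)}$ tensored with a finite Hermitian matrix. This gives the first two claims. For $a\in\Gamma_0$ and $b\in\Gamma_\lambda$, the coproduct gives
$$
[\deb,a]\,b=\big(q_i^{\lambda_i/2}(E_i\az a)\,b\big)_{i\in I}\;.
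$$
This is bounded by Proposition \ref{prop:PW}, and so is $[\deb^\dag,a]=-[\deb,a^*]^\dag$.
\end{proof}

From now on $D_\lambda$ denotes the closure.

\section{Property (T) and spectral gaps}\label{sec:main}

\subsection{The trivial module}
Let $C_q$ be the symmetric $q$-Cartan matrix, with entries
$$
(C_q)_{ii}=[2]_i\;,\qquad (C_q)_{ij}=-\big([a_{ij}]_i[a_{ji}]_j\big)^{1/2}\quad(i\neq j)\;,
$$
and let $\kappa$ be its least eigenvalue. Let $r$ be the norm of the matrix with zero diagonal and off-diagonal entries $\sqrt{a_{ij}a_{ji}}$. Thus $r<2$ in finite type and $r=2$ in affine type.

\begin{thm}\label{thm:T}
Let $0<q<1$, and suppose that $\min(|a_{ij}|,|a_{ji}|)\leq1$ for all $i\neq j$.
\begin{itemize}
\item[(i)] If $\kappa>0$, then $U_q(\g)$ has property {\rm(T)}. More precisely, if $M$ is a unitary module and $v\in M_\mu$ with all $\mu_i=0$, then
\begin{equation}\label{eq:T}
\sum\nolimits_i\|E_iv\|^2\geq\sum\nolimits_i[2]_i\|Q_iv\|^2\geq\kappa\,\|Q_Iv\|^2\;.
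\end{equation}
\item[(ii)] If $q+q^{-1}>r$, then $\kappa\geq q+q^{-1}-r$.
\item[(iii)] The constant $\kappa$ is optimal in every finite type. It is also optimal in type $A_\ell^{(1)}$ with $\ell\geq2$, where $\kappa=q+q^{-1}-2$.
\end{itemize}
In particular, a quantum affine algebra has property {\rm(T)} if and only if its type is not $A_1^{(1)}$.
\end{thm}

\begin{proof}
(i) The first inequality is \eqref{eq:rankone}. For the second, consider the bounded operator $H=\sum_i[2]_iQ_i$ on $\hM_\mu$, whose kernel is $\hM^I_\mu$. Given $w\in\hM_\mu$, put $x_i=[2]_i^{1/2}\|Q_iw\|$. Proposition \ref{prop:angle} and \eqref{eq:FNW} give
$$
\|Hw\|^2\geq\sum\nolimits_{i,j}(C_q)_{ij}x_ix_j\geq\kappa\sum\nolimits_ix_i^2=\kappa\inner{w,Hw}\;.
$$
So $H$ has no spectrum in $(0,\kappa)$, which proves \eqref{eq:T}. On a weight space with some $\mu_i\neq0$ we have $\|E_iv\|^2+\|F_iv\|^2\geq\|v\|^2$. Summing over weights, we obtain property (T) with $\varepsilon=\min(1,\kappa)$.

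(ii) Let $a_{ji}=-1$ and $a_{ij}=-a$. The product $[a]_i[2]_i$ is a sum of $2a$ powers $q_i^k$ with $|k|\leq a$, symmetric under $k\mapsto-k$. Hence $[a]_i[2]_i\leq a[2]_j$, and $c_{ij}^2\leq a/[2]_i^2\leq a/[2]^2$. So the matrix $A$ with unit diagonal and off-diagonal entries $-c_{ij}$ satisfies
\begin{equation}\label{eq:Abound}
A\geq1-r/[2]\;.
\end{equation}
Since $(C_q)_{ij}=[2]_i^{1/2}A_{ij}[2]_j^{1/2}$ and $[2]_i\geq[2]$, the claim follows.

(iii) In finite type let $M$ be the irreducible module whose highest weight is the highest root, and choose unit vectors $x_i\in M_{\alpha_i}$. On $M_0$, which has dimension $|I|$, we have $\sum_i\|E_iv\|^2=\sum_i|\inner{F_ix_i,v}|^2$. The eigenvalues of this form are those of the Gram matrix of the $F_ix_i$. Its diagonal entries are $[2]_i$. For $i\neq j$ we have $F_jx_i=0$ and $\dim M_{\alpha_i+\alpha_j}\leq1$, so
$$
|\inner{F_ix_i,F_jx_j}|=\|E_jx_i\|\,\|E_ix_j\|=|(C_q)_{ij}|\;.
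$$
The Dynkin diagram is a tree, so the phases of the $x_i$ can be chosen to make the Gram matrix equal to $C_q$.

In type $A_\ell^{(1)}$ let $W$ be the loop module of the vector representation. It has an orthonormal basis $(w_k)_{k\in\Z}$ with $E_iw_{k+1}=w_k$ if $k\equiv i$ modulo $\ell+1$, and $E_iw_{k+1}=0$ otherwise. For $v=\sum_kx_k\bar w_k\otimes w_k$ in $(\overline{W}\otimes W)_0$, formula \eqref{eq:int} gives
$$
\sum\nolimits_i\|E_iv\|^2=\sum\nolimits_k|q^{-1/2}x_{k+1}-q^{1/2}x_k|^2\;.
$$
The bottom of the spectrum of this form on $\ell^2(\Z)$ is $q+q^{-1}-2$.

Finally, every affine type except $A_1^{(1)}$ satisfies the hypothesis on the $a_{ij}$, and $A_1^{(1)}$ was treated in Sec.~\ref{sec:sl2}.
\end{proof}

Remark: by the Peter--Weyl theorem, $\kappa$ is the first non-zero eigenvalue of $\deb^\dag\deb$ on functions on the finite-dimensional full quantum flag manifold. For $SU_q(\ell+1)$ it equals $q+q^{-1}-2\cos\frac{\pi}{\ell+1}$, which stays bounded away from zero as $\ell\to\infty$. Every simply laced Kac--Moody type has property (T) for small $q$. For $E_{10}$, where $r=2.0065\ldots$, any $q\leq0.92$ will do.

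\subsection{Higher cohomology}
Order the set $I$. For a unitary module $M$ put
$$
C_m=\bigoplus\nolimits_{|J|=m}\hM_0^J\;,\qquad(\partial v)_J=\sum\nolimits_{i\notin J}\epsilon(J,i)\,v_{J\cup i}\;,
$$
where $\epsilon(J,i)=(-1)^{\#\{j\in J\,:\,j<i\}}$. Then $\partial:C_m\to C_{m-1}$ has square zero. If $\g$ is affine and $|I|=\ell+1$, the proper subsets $J$ label the faces of a chamber of the building, with stabilizers $U_J$. So $C_\ell\to\cdots\to C_0$ is the analogue of the complex of equivariant cochains on the building with values in $\hM$. Its term of cohomological degree $k$ is $C_{\ell-k}$.

\begin{thm}\label{thm:Garland}
Let $\g$ be affine, not of type $A_1^{(1)}$. For every unitary module,
$$
(\partial+\partial^*)^2\geq m\Big(1-\frac{2}{q+q^{-1}}\Big)\qquad\text{on }C_m\;.
$$
In particular, the cohomology vanishes in the degrees $0<k<\ell$.
\end{thm}

\begin{proof}
Let $v\in C_m$, and expand $\|\partial v\|^2+\|\partial^*v\|^2$. Discard the diagonal terms of $\|\partial^*v\|^2$, which are non-negative. Since $\epsilon(J\cup i,j)\epsilon(J\cup j,i)=-\epsilon(J,i)\epsilon(J,j)$, what remains is
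$$
\sum_{|J|=m-1}\Big(\sum_{i\notin J}\|v_{J\cup i}\|^2+\sum_{\substack{i,j\notin J\\ i\neq j}}\epsilon(J,i)\epsilon(J,j)\inner{v_{J\cup i},Q_{J\cup\{i,j\}}v_{J\cup j}}\Big)\;.
$$
Put $\sigma=1-2/[2]$. By Proposition \ref{prop:angle}, \eqref{eq:Abound} and Lemma \ref{lemma:links}, the bracket is at least $\sigma\sum_{i\notin J}\|v_{J\cup i}\|^2$. Each component of $v$ occurs for $m$ subsets $J$, so the total is at least $m\sigma\|v\|^2$. For $m\geq1$ the operator $L=(\partial+\partial^*)^2$ is thus invertible on $C_m$. It preserves the space of cycles, and every cycle $v$ equals $\partial\partial^*L^{-1}v$.
\end{proof}

\subsection{Highest weight modules and the operators $D_\lambda$}

\begin{thm}\label{thm:gap}
Let $\g$ be affine with $|I|\geq3$, and let $0<q<1$. For every $\lambda\in\Lambda$ there is $\kappa_\lambda>0$ with the following properties.
\begin{itemize}
\item[(i)] For every unitary module $M$ and every $v\in M_\lambda$,
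$$
\sum\nolimits_i\|E_iv\|^2\geq\kappa_\lambda\|Q_Iv\|^2\;.
$$
So if the left hand side is smaller than $\kappa_\lambda\|v\|^2$, then $\lambda$ is dominant and $\hM$ contains $V(\lambda)$.
\item[(ii)] Every non-zero point $x$ of the spectrum of $D_\lambda$ has $x^2\geq\kappa_\lambda$. The kernel of $D_\lambda$ in $\HH_\lambda$ is the completion of $\overline{V(\lambda)}\otimes v_\lambda$ if $\lambda$ is dominant, and is zero otherwise.
\end{itemize}
\end{thm}

Part (ii) follows from Proposition \ref{prop:PW} and part (i) for $M=V(\nu)$. If $\lambda$ is not dominant, (i) holds with $\kappa_\lambda=1$. So let $\lambda$ be dominant, and suppose that (i) fails. By \eqref{eq:rankone}, the inequality $\sum_i\|Q_iv\|^2\geq\varepsilon\|Q_Iv\|^2$ then fails for every $\varepsilon>0$. Replace $v$ by $Q_Iv$, normalize, and approximate by vectors of $M$. This yields a sequence of unitary modules $M$ and of unit vectors $v\in M_\lambda$ with
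\begin{equation}\label{eq:seq}
Q_iv\to0\quad\text{for all }i\;,\qquad\|Q_Iv\|\to1\;.
\end{equation}
We suppress the index of the sequence, and write $\approx$ between sequences whose difference tends to zero in norm.

Let $V=V(\lambda)$. The \emph{depth} of a weight $\mu$ is the height of $\lambda-\mu$, and $V_n$ denotes the sum of the weight spaces of depth at most $n$. Every $J\subset I$ with one or two elements has finite type, so $U_JV_n$ is finite-dimensional.

\begin{lemma}\label{lemma:approx}
For each $n$ there are bounded sequences of weight-preserving maps $\psi:V_n\to M$ and of $U_J$-linear maps $\psi_J:U_JV_n\to M$, for $1\leq|J|\leq2$, such that
$$
\psi v_\lambda=v\;,\qquad\psi_J|_{V_n}\approx\psi\;,\qquad\psi^*\psi\approx1\;.
$$
\end{lemma}

\begin{proof}
We use three remarks. A $U_J$-linear map commutes with $Q_j$ for $j\in J$. It can be prescribed freely as a weight-preserving map from $U_J$-highest weight vectors to $P_JM$. Its norm is attained on the $U_J$-highest weight vectors, and those of $U_JV_n$ lie in $V_n$. By the last remark, the assertions for $n$ imply $\psi_J\approx\psi_j$ on $U_jV_n$ whenever $j\in J$.

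For $n=0$ put $\psi_Jv_\lambda=P_Jv$. Lemma \ref{lemma:rank2} gives $P_Jv\approx v$.

Assume the claim for $n$, and let $W$ be the part of $V$ of depth exactly $n+1$. Then $W=\sum_iQ_iW$ and $Q_iW\subset F_iV_n$. Fix weight-preserving linear maps $W\to Q_iW$, $x\mapsto x_i$, with $x=\sum_ix_i$. Extend $\psi$ by
$$
\psi x=\sum\nolimits_i\psi_ix_i\;,\qquad x\in W\;.
$$
For $y\in Q_iW$ and any $j$ we have
\begin{equation}\label{eq:step1}
Q_j\psi_iy\approx Q_j\psi_{\{i,j\}}y=\psi_{\{i,j\}}Q_jy\approx\psi_jQ_jy\;.
\end{equation}
Summing over $i$ gives
\begin{equation}\label{eq:step2}
Q_j\psi x\approx\psi_jQ_jx\;,\qquad x\in W\;.
\end{equation}

Let $y\in Q_iW$ and $e=\psi y-\psi_iy$. By \eqref{eq:step1} and \eqref{eq:step2}, $Q_je\approx0$ for all $j$. On the other hand $e=\sum_je_j$, where the vectors $e_j=\psi_j(y_j-\delta_{ij}y)$ are bounded and fixed by $Q_j$. Hence
$$
\|e\|^2=\sum\nolimits_j\inner{Q_je,e_j}\to0\;.
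$$
So $\psi\approx\psi_i$ on $Q_iW$, and therefore $\psi\approx\psi_J$ on $Q_JW=\sum_{j\in J}Q_jW$.

For $x\in P_JW$, \eqref{eq:step2} gives $Q_j\psi x\approx0$ for $j\in J$. Thus $P_J\psi x\approx\psi x$ by Lemma \ref{lemma:rank2}. Since $U_JV_{n+1}=U_JV_n\oplus U_JP_JW$, we can extend $\psi_J$ by putting $\psi_Jx=P_J\psi x$ on $P_JW$. Then $\psi_J\approx\psi$ on $V_{n+1}$.

Finally, for $x\in W$ and $y$ of depth $n$,
$$
\inner{\psi x,\psi F_iy}\approx\inner{\psi_ix,F_i\psi_iy}=\inner{\psi_iE_ix,\psi_iy}\approx\inner{E_ix,y}=\inner{x,F_iy}\;.
$$
The vectors $F_iy$ span $W$, so $\psi^*\psi\approx1$ on $V_{n+1}$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:gap}. Put $R_\lambda=q^{(\rho,\lambda)}R$, and let $\varepsilon_n$ be its Hilbert--Schmidt norm on the orthogonal complement of $V_n$ in $V$. By \eqref{eq:qdim}, $\varepsilon_n\to0$.

Fix $n$, and extend the maps $\psi$ and $\psi_i$ of Lemma \ref{lemma:approx} by zero on the orthogonal complements of their domains. Then $\varphi=\psi R_\lambda$ and $\varphi_i=\psi_iR_\lambda$ belong to $(\overline{V}\otimes M)_0$, and $P_i\varphi_i=\varphi_i$ by \eqref{eq:int}. Since $\psi_i\approx\psi$ on $V_n$ and $\|\psi_i\|\to1$, we have
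$$
\limsup\|Q_i\varphi\|\leq\limsup\|\varphi-\varphi_i\|\leq\varepsilon_n\;.
$$
The invariant operator $P_I\varphi$ maps $v_\lambda$ into $\hM^I$, while $\varphi v_\lambda=v$. So $\|Q_Iv\|\leq\|Q_I\varphi\|$. Applying \eqref{eq:T} to the module $\overline{V}\otimes M$, we get
$$
\limsup\|Q_Iv\|^2\leq\kappa^{-1}\varepsilon_n^2\sum\nolimits_i[2]_i\;.
$$
For large $n$ this contradicts \eqref{eq:seq}. \qed

\appendix
\section{Some facts about projections}\label{app:A}
Let $P,P'$ be orthogonal projections, let $P\wedge P'$ be the projection onto the intersection of their ranges, and put $Q=1-P$, $Q'=1-P'$. The cosine of the Friedrichs angle is
$$
c=c(P,P')=\|PP'-P\wedge P'\|\;.
$$
Its square is the supremum of $0$ and of the points other than $1$ in the spectrum of $PP'P$. One has $c(Q,Q')=c$, see \cite[Sec.~3]{Kas11}. Splitting off the common component $(Q\wedge Q')v$ from $Qv$ and $Q'v$ gives the inequality
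\begin{equation}\label{eq:FNW}
\mathrm{Re}\inner{Qv,Q'v}\geq-c\,\|Qv\|\,\|Q'v\|\;,
\end{equation}
familiar from the theory of spin chains \cite{FNW92}. It implies $(Q+Q')^2\geq(1-c)(Q+Q')$, and hence
\begin{equation}\label{eq:two}
Q+Q'\geq(1-c)(1-P\wedge P')\;.
\end{equation}

Let $\sigma>0$. Call a finite family of projections $(P_i)$ \emph{$\sigma$-separated} if there are numbers $\gamma_{ij}=\gamma_{ji}\geq c(P_i,P_j)$ such that the matrix with unit diagonal and off-diagonal entries $-\gamma_{ij}$ is at least $\sigma$.

\begin{lemma}\label{lemma:links}
If $(P_i)_{i\in I}$ is $\sigma$-separated, then so is $(P_i\wedge\bigwedge_{j\in J}P_j)_{i\notin J}$, for every $J\subset I$.
\end{lemma}

\begin{proof}
By induction we may assume $J=\{k\}$. Kassabov \cite[Lemma 4.2]{Kas11} proved that
$$
c(P_i\wedge P_k,P_j\wedge P_k)\leq\frac{\gamma_{ij}+\gamma_{ik}\gamma_{jk}}{\sqrt{(1-\gamma_{ik}^2)(1-\gamma_{jk}^2)}}\;.
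$$
The matrix formed with these bounds is the Schur complement of the entry $(k,k)$ in the original matrix, rescaled to have unit diagonal. The Schur complement is at least $\sigma$, and its diagonal entries are at most $1$. So the rescaled matrix is at least $\sigma$ as well.
\end{proof}

\section{Classical loop groups}\label{app:B}
Let $q=1$, and let $\g$ be the untwisted affinization of a simple Lie algebra $\g_0$ with highest root $\theta$. Thus $E_0=f_\theta\otimes t$, while $E_i\in\g_0$ for $i\neq0$. Proposition \ref{prop:angle} remains valid, but the matrix $C_1$ is singular. We check that the conclusions do fail.

Let $W$ be a non-trivial finite-dimensional irreducible $\g_0$-module, and let $|z|=1$, $z\neq1$. Let $x\otimes t^n$ act on $W\otimes W^*\otimes\C[t,t^{-1}]$ by $(x\otimes1+z^n\,1\otimes x)\,t^n$. This module is unitary. Its $\g_0$-invariant vectors are spanned by the $vt^n$, where $v$ is the canonical tensor. We have
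$$
\|F_0v\|=\|E_0v\|=|z-1|\,\|(1\otimes f_\theta)v\|\neq0\;.
$$
So the completion has no non-zero invariant vector, while $v$ becomes almost invariant as $z\to1$. Hence property (T) fails.

Next let $\lambda=k\Lambda_0$ be the vacuum weight of level $k\geq1$, and define $D_\lambda$ on the Peter--Weyl sum as in Sec.~\ref{sec:flag}. The Sugawara operators $L_n$ act on $V(\lambda)$ with a central charge $c>0$, and satisfy $[L_m,x\otimes t^n]=-n\,x\otimes t^{m+n}$ \cite[Ch.~12]{Kac90}. For $n\geq2$ the vector $x_n=L_{-n}v_\lambda$ is killed by all $E_i$ with $i\neq0$, and $E_0x_n=(f_\theta\otimes t^{1-n})v_\lambda$. Therefore
$$
\|x_n\|^2=\frac{c\,(n^3-n)}{12}\;,\qquad\sum\nolimits_i\|E_ix_n\|^2=k(n-1)\;.
$$
Shifting the grading, we may regard $x_n$ as a vector of $V(\lambda+n\delta)_\lambda$, where $\delta$ is the null root. This weight space contains no highest weight vector. So $D_\lambda^2$ has a positive eigenvalue not exceeding $12k/(c\,n(n+1))$ for every $n\geq2$, and there is no spectral gap.

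\end{document}
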